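\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Rc}{\mathcal R}

\title[The amplitude of convection]{The amplitude of convection in an
infinite layer near the critical Rayleigh number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study three-dimensional Rayleigh--B\'enard convection at infinite
Prandtl number in an unbounded layer, at $1+\eps$ times the critical
Rayleigh number. We prove that the radius of the global attractor in
the uniform norm is $\eps^{1/4}$, up to a logarithmic factor. Thus
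convection sets in continuously, uniformly in the aspect ratio, but
Landau's square root bound, which holds in the mean, fails pointwise.
\end{abstract}
\maketitle

\section{Introduction}
A viscous fluid fills the layer $\Omega=\R^2\times(0,\pi)$, with
coordinates $(x,z)$, and is heated from below. At infinite Prandtl
number its temperature $T$ and velocity $u$ satisfy
\begin{equation}\label{eq:RB}
\pa_tT+u\cdot\nabla T=\Delta T,\qquad
-\Delta u+\nabla p=R_cTe_3,\qquad \operatorname{div}u=0,
\end{equation}
with $T=0$ at $z=0$ and $T=-(1+\eps)\pi$ at $z=\pi$. The plates are
either both rigid or both stress-free. The constant $R_c$, defined in
\eqref{eq:Rc}, is chosen so that the Rayleigh number is $1+\eps$ times
its critical value $\pi^4R_c$. This value is $27\pi^4/4$ for free
plates and about $1708$ for rigid ones; see \cite{Ch} for the
background. The function $\theta=T+(1+\eps)z$ measures the deviation
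from pure conduction.

For small $\eps>0$ conduction is unstable to waves whose horizontal
wave vectors lie near a circle $|\xi|=k_c$. Landau's law predicts that
the instability saturates at an amplitude of order $\sqrt\eps$
\cite{MV}. For the Boussinesq system and related models this is
understood in two situations. If a period lattice is fixed before
$\eps$ tends to zero, bifurcation theory applies \cite{Yu,Ra,MW}, with
constants that depend on the lattice. If there is only one unbounded
direction, small solutions are governed by a Ginzburg--Landau equation
and end up of size $O(\sqrt\eps)$ \cite{Ec,Sc1,MS,Sc2}; see also the
survey \cite{Mi}. In the full layer, special solutions such as
quasipatterns and domain walls have been constructed \cite{BI,HI}, and
the energy method \cite{Jo} controls disturbances which are periodic
or have finite energy.

The size of an arbitrary bounded solution in the full layer has, to
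our knowledge, remained an open problem. The difficulty is that a
continuum of directions becomes unstable at once, so that no finite
system of amplitude equations is available. We know of no earlier
proof even that the amplitude tends to zero with $\eps$, uniformly in
the size of the period cell.

Let $M(\eps)$ be the supremum of $\|\theta\|_\infty$ over the bounded
solutions defined for all $t\in\R$. These solutions form the global
attractor, and every bounded solution satisfies
$\limsup_{t\to\infty}\|\theta(t)\|_\infty\le M(\eps)$. Our main result,
Theorem~\ref{thm:main} below, says that $M(0)=0$ and that, for small
$\eps>0$,
\begin{equation}\label{eq:intro}
\frac{c\,\eps^{1/4}}{|\log\eps|^{1/2}}\le M(\eps)\le
\frac{C\,\eps^{1/4}}{|\log\eps|^{1/4}}.
\end{equation}
No smallness, decay or periodicity of the data is assumed. On the
other hand, the mean of $\theta^2$ over any disc of radius
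$\eps^{-1/2}$ is $O(\eps)$ on the attractor, as Landau's law predicts.

The strategy comes from Fournais and Helffer \cite{FH}, who proved a
uniform square root bound for a superconductor near its second
critical field. There too the linear operator has an infinite
dimensional kernel at the threshold, namely the lowest Landau level.
They first prove by compactness that the supremum is small. They then
show that the solution, divided by its supremum, approaches an element
of the kernel, which the nonlinearity forces to vanish. The decisive
point is that a cut-off solution lies nearly in the kernel, so that
the sign of the projected nonlinearity makes a bound on its growth at
infinity improve itself.

Here the kernel consists of solutions of a Helmholtz equation, and two
further ingredients are needed. Since the nonlinearity conserves
energy, the sign has to come from the distortion of the mean
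temperature; this is a local form of an effect used by Malkus and
Veronis \cite{MV} and Howard \cite{Ho}. To exclude short bursts in
time we construct an approximate Lyapunov functional, whose leading
part goes back to Busse's extremum principle \cite{Bu}. Our use of
slowly varying weights follows \cite{CE,MS}.

We close with the optimality of \eqref{eq:intro}. The lower bound is
given by a system of concentric rings which grows out of the
conducting state. An enhanced amplitude at the centre of such rings
was found by formal methods in \cite{BS,PZM}. Thus $1/4$ is the true
exponent, and a logarithmic correction is really present. We do not
determine the power of the logarithm. Nor do we treat finite Prandtl
numbers, where inertia drives a mean flow of long range.

\section{Uniform estimates on the convection system}
Let $\mathcal V=H^2_0(0,\pi)$ for rigid plates and
$\mathcal V=H^2\cap H^1_0(0,\pi)$ for free plates. For $w\in\mathcal V$
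and $g\in H^1_0(0,\pi)$ put
\[
\fa_\kappa[w]=\|w''\|^2+2\kappa\|w'\|^2+\kappa^2\|w\|^2,\qquad
\fb_\kappa[g]=\|g'\|^2+\kappa\|g\|^2,
\]
and define
\begin{equation}\label{eq:Rc}
R(\kappa)=\inf_{w,g}\frac{\fa_\kappa[w]\,\fb_\kappa[g]}
{\kappa\langle w,g\rangle^2},\qquad R_c=\min_{\kappa>0}R(\kappa).
\end{equation}
As usual no horizontal through-flow is imposed, so the velocity is
\[
u=U\theta:=R_c(\nabla_x\pa_z\phi,\,-\Delta_x\phi),\qquad
\Delta^2\phi=\theta,
\]
with $\phi=\pa_z\phi=0$ on rigid plates and $\phi=\pa_z^2\phi=0$ on
free plates. Writing
\[
K\theta=(U\theta)_3,\qquad L=-\Delta-K,\qquad
N(\theta,\theta')=-U\theta\cdot\nabla\theta',
\]
we bring \eqref{eq:RB} to the form
\begin{equation}\label{eq:B}\tag{$B_\eps$}
\pa_t\theta+L\theta=\eps K\theta+N(\theta,\theta),\qquad
\theta|_{\pa\Omega}=0.
\end{equation}
Throughout, $0\le\eps\le1$. The letters $c,C$ denote positive
constants which depend only on the type of plates.

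We recall the elementary theory. Let $\Omega_y=B(y,1)\times(0,\pi)$.
By Lemma~\ref{lem:weight} below and the Sobolev imbedding,
\begin{equation}\label{eq:U}
\|U\theta\|_{C^{1/2}(\overline\Omega)}\le
C\sup_y\|\theta\|_{L^2(\Omega_y)}.
\end{equation}
The same lemma shows that $U$ is continuous under bounded, locally
uniform convergence. By \eqref{eq:U} and the maximum principle for
$T$, every $\theta_0\in L^\infty(\Omega)$ gives a unique global bounded
solution. If $\|\theta_0\|_\infty\le b$, comparison of $T$ with barriers
$e^{-c_bt}(e^{2\gamma_b\pi}-e^{\gamma_bz})$, with $\gamma_b$ large, gives
\begin{equation}\label{eq:max}
\|\theta(t)\|_\infty\le2\pi+C_be^{-c_bt}.
\end{equation}
By parabolic regularity, bounded solutions have bounded derivatives
away from the initial time. In particular, a uniformly bounded
sequence of solutions has a subsequence which converges locally
uniformly to a solution.

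\begin{theorem}\label{thm:main}
There exist $\eps_0,c,C>0$ with the following property. For
$0\le\eps\le\eps_0$ and $b\ge2\pi$, the solutions of \eqref{eq:B} satisfy
\begin{equation}\label{eq:lim}
\lim_{t\to\infty}\ \sup_{\|\theta_0\|_\infty\le b}\|\theta(t)\|_\infty
=M(\eps).
\end{equation}
Moreover $M(0)=0$, and \eqref{eq:intro} holds for $0<\eps\le\eps_0$.
\end{theorem}

\begin{proof}
By \eqref{eq:max}, a bounded solution on $\R\times\Omega$ is bounded by
$2\pi$. Each of its time slices is therefore an admissible initial
value, and the supremum in \eqref{eq:lim} is at least $M(\eps)$ for
every $t$.

Suppose that there are solutions $\theta_n$, with data bounded by $b$,
and points with $t_n\to\infty$ such that
$|\theta_n(t_n,x_n,z_n)|\ge M(\eps)+\delta$ for some $\delta>0$. A
subsequence of $\theta_n(t_n+t,x_n+x,z)$ converges to a bounded solution
on $\R\times\Omega$ whose supremum exceeds $M(\eps)$. This is absurd,
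and \eqref{eq:lim} follows. The other assertions are contained in
Theorems~\ref{thm:global} and \ref{thm:lower} below.
\end{proof}

\section{Estimates for the global problem}
Let $S(\eps)$ be the set of bounded solutions of \eqref{eq:B} on
$\R\times\Omega$. For $\theta\in S(\eps)$ we write
$a=\|\theta\|_{L^\infty(\R\times\Omega)}$. Then \eqref{eq:U},
\eqref{eq:max} and the local estimates for linear parabolic equations
give
\begin{equation}\label{eq:grad}
a\le2\pi,\qquad\|U\theta\|_\infty+\|\nabla\theta\|_\infty\le Ca.
\end{equation}

\begin{theorem}\label{thm:global}~\\
(i) $S(0)=\{0\}$.\\
(ii) If $\eps>0$ and $\theta\in S(\eps)$, then for all $t$ and $y$,
\[
\int_{B(y,\eps^{-1/2})\times(0,\pi)}\theta(t)^2\le C.
\]
(iii) For small $\eps>0$ we have $M(\eps)^4\le C\eps/|\log\eps|$.
\end{theorem}

Parts (i) and (ii) will follow from Proposition~\ref{prop:energy}
below. For part (iii) we begin with a qualitative consequence of (i).

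\begin{lemma}\label{lem:small}
$M(\eps)\to0$ as $\eps\searrow0$.
\end{lemma}

\begin{proof}
Otherwise there are $\eps_n\to0$ and $\theta_n\in S(\eps_n)$ which,
after a translation, satisfy $|\theta_n(0,0,z_n)|\ge\delta>0$. A
subsequence converges to a nonzero element of $S(0)$, contrary to (i).
\end{proof}

We now separate the critical modes from the others. The operators
$U,K,L$ are Fourier multipliers in $x$ whose symbols act on
$L^2(0,\pi)$. We put $\kappa=|\xi|^2$ and identify multipliers with
their symbols. The words \emph{even} and \emph{odd} refer to the
reflection $z\mapsto\pi-z$, which commutes with $K$ and $L$.

By Lemma~\ref{lem:spec} below, the lowest eigenvalue $\mu(\kappa)\ge0$
of $L_\kappa$ is simple and has a real, even, normalized eigenfunction
$\Theta_\kappa$, analytic in $\kappa$. It vanishes only at
$\kappa_c=k_c^2$, and exactly to second order. Hence
$\nu=\operatorname{sgn}(\kappa-\kappa_c)\sqrt\mu$ is analytic, with a
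simple zero. Let $A$ be the square root of $L$ which equals $\nu$ on
$\Theta_\kappa$ and is positive on the orthogonal complement. Fix
$\beta\in C_0^\infty(\R)$ with $\beta=1$ near $\kappa_c$, and define
$f=F\theta$, $\theta_c$ and $s=P\theta$ by
\[
\hat f=\beta(\kappa)\langle\hat\theta,\Theta_\kappa\rangle,\qquad
\hat\theta_c=\hat f\,\Theta_\kappa,\qquad s=\theta-\theta_c.
\]
We also write $D=\Delta_x+\kappa_c$, $\Theta=\Theta_{\kappa_c}$ and
$W=K_{\kappa_c}\Theta$.

The letter $m$, with or without an index, stands for a multiplier with
smooth, compactly supported symbol. Such an operator has a Schwartz
kernel and is bounded on $L^\infty$. On functions whose spectrum lies
in a fixed disc, such as $f$ and its powers, every smooth multiplier
is of this kind.

For $0<\eta\le1$ and $y\in\R^2$ we use the weight
\[
\chi(x)=(1+\eta^2|x-y|^2)^{-1},\qquad
\langle g,h\rangle_\chi=\langle\chi g,\chi h\rangle,\qquad
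\|g\|_{1,\chi}^2=\|g\|_\chi^2+\|\nabla g\|_\chi^2.
\]
Here $|\nabla\chi|\le\eta\chi$ and $\|1\|_\chi\le C/\eta$.
Lemma~\ref{lem:weight} shows that all our bounded multipliers are
bounded for $\|\cdot\|_\chi$, and that moving a multiplier across
$\langle\cdot,\cdot\rangle_\chi$ costs $O(\eta)$. These estimates are
uniform in $\eta$ and $y$.

\begin{proof}[Proof of Theorem~\ref{thm:global} (iii)]
Let $\theta\in S(\eps)$. We may assume that $a\ge\sqrt\eps$. By
Lemma~\ref{lem:small}, both $a$ and $\eta:=(\eps+a^4)^{1/2}$ are as
small as we please. Proposition~\ref{prop:L4} below gives, for all $t$
and $y$,
\[
\|s\|_{L^2(\Omega_y)}\le Ca^2,\qquad
\int_{B(y,1/\eta)}\bigl(f^4+|Df|^2\bigr)\le C\eta^2.
\]
By \eqref{eq:grad}, $\sup_{t,y}\|\theta\|_{L^2(\Omega_y)}\ge ca$. Since
$\|\theta_c\|_\infty\le C\|f\|_\infty$, there is a point where
$|f|\ge ca$. Applying Proposition~\ref{prop:rellich} at this point we get
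\[
a^4\log(1/\eta)\le C(\eps+a^4).
\]
As $\eta$ is small, the last term can be absorbed, so
$a^4\log(1/\eta)\le C\eps$. In particular $\eta^2\le2\eps$, and (iii)
follows.
\end{proof}

The remaining proofs involve the quantities
\[
E(t)=\|\theta(t)\|_\chi^2,\qquad Q(t)=\|A\theta(t)\|_\chi^2.
\]
The symbol $A$ degenerates only on $\Theta_\kappa$ at $\kappa=\kappa_c$.
Hence Lemma~\ref{lem:weight} gives
\begin{equation}\label{eq:coer}
\|Pg\|_{1,\chi}\le C\|APg\|_\chi,\qquad
\|s\|_{1,\chi}+\|Df\|_\chi\le CQ^{1/2}.
\end{equation}
Subtracting from each symbol its value at $\kappa_c$ and dividing by
$\kappa-\kappa_c$, we find
\begin{equation}\label{eq:div}
\theta_c=\Theta f+m_1Df,\qquad
U\theta_c=(\kappa_c^{-1}W'\nabla_xf,\,Wf)+m_2Df,
\end{equation}
where the symbols are smooth also in $z$. For functions $g$ of $x$
define
\[
Zg=\frac{W'\Theta}{2\kappa_c}\,\Delta_xg+(W\Theta)'g.
\]
This function is odd in $z$, and
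\begin{equation}\label{eq:Z}
Z(f^2)=\kappa_c^{-1}W'\Theta\,|\nabla f|^2+W\Theta'f^2
+\kappa_c^{-1}W'\Theta\,fDf.
\end{equation}
Since $N(\theta,\theta)=N(\theta_c,\theta_c)+N(\theta_c,s)+N(s,\theta)$,
it follows from \eqref{eq:grad}--\eqref{eq:Z} that
\begin{equation}\label{eq:N}
N(\theta,\theta)=-Z(f^2)+\Rc,\qquad\|\Rc\|_\chi\le CaQ^{1/2}.
\end{equation}

The functions $W$ and $\Theta$ are nonzero and solve a linear system
with constant coefficients. So they are analytic on $[0,\pi]$, and both
vanish at $0$. Their Taylor series show that $W'\Theta$ and $W\Theta'$
have the same strict sign for small $z>0$. We can therefore fix an odd
$\zeta\in C_0^\infty(0,\pi)$ with $\int\zeta W'\Theta>0$ and
$\int\zeta W\Theta'=1$. Then \eqref{eq:Z} yields the pointwise inequality
\begin{equation}\label{eq:sign}
f^2\le\int_0^\pi\zeta\,Z(f^2)\,dz+C|fDf|.
\end{equation}
It plays the role of the positivity of the quartic term in \cite{FH}.

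\begin{proposition}\label{prop:energy}
Let $\theta\in S(\eps)$ and $\eps\le\eta^2\le1$. Then, for every time
$t$ and every interval $J$ of length $\eta^{-2}$,
\begin{equation}\label{eq:EQ}
E(t)\le C,\qquad\int_JQ\le C.
\end{equation}
If $\eps=0$, then $\theta=0$.
\end{proposition}

\begin{proof}
We first pair \eqref{eq:B} with $\theta$. By Lemma~\ref{lem:weight},
\[
\langle L\theta,\theta\rangle_\chi=Q+O(\eta Q^{1/2}E^{1/2}).
\]
The nonlinear term equals
$\frac12\int\theta^2\,U\theta\cdot\nabla\chi^2$, and
\[
\theta^2U\theta=\theta_c^2\,U\theta_c+\theta^2\,Us
+s(\theta+\theta_c)U\theta_c.
\]
The horizontal part of the first term is odd and contributes nothing.
By \eqref{eq:coer} the other two contribute
$O(\eta Q^{1/2}E^{1/2})$. Therefore
\begin{equation}\label{eq:up}
E'+Q\le C\eta^2E.
\end{equation}

Next we pair \eqref{eq:B} with $\zeta$. Since $\zeta$ is odd, the linear
terms involve only $s$. After an integration by parts, those without a
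time derivative are bounded by $C\eta^{-1}\|s\|_{1,\chi}$. By
\eqref{eq:N} and \eqref{eq:sign},
\[
\frac d{dt}\langle s,\zeta\rangle_\chi+\|f\|_\chi^2\le C\eta^{-1}Q^{1/2}.
\]
Both $|\langle s,\zeta\rangle_\chi|$ and $\|s\|_\chi^2$ are at most
$C\eta^{-1}Q^{1/2}$, and $E\le C(\|f\|_\chi^2+\|s\|_\chi^2)$. Let
\[
J=[t-3\eta^{-2},t-2\eta^{-2}],\qquad J^*=[t-4\eta^{-2},t-\eta^{-2}].
\]
Integrate against a cut-off function of time which equals $1$ on $J$, is
supported in $J^*$ and has slope at most $\eta^2$. We obtain
\[
\int_JE\le C\eta^{-1}\int_{J^*}Q^{1/2}
\le C\eta^{-2}\Bigl(\int_{J^*}Q\Bigr)^{1/2}.
\]
By \eqref{eq:up}, $E(t)\le C\min_JE$. Hence
\begin{equation}\label{eq:down}
E(t)\le C\Bigl(\int_{J^*}Q\Bigr)^{1/2}.
\end{equation}

The bound now improves itself. The number $E_*=\sup_tE(t)$ is finite,
being at most $C\eta^{-2}$. By \eqref{eq:up}, $\int_{J^*}Q\le CE_*$. So
\eqref{eq:down} gives $E_*\le CE_*^{1/2}$, and \eqref{eq:EQ} follows.

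If $\eps=0$ we may let $\eta\to0$ with $y=0$. Monotone convergence in
\eqref{eq:EQ} shows that $A\theta\in L^2(\R\times\Omega)$. For fixed $t$
the interval $J^*$ recedes to $-\infty$, so the right side of
\eqref{eq:down} tends to zero. Thus $\theta(t)=0$.
\end{proof}

This proves parts (i) and (ii) of Theorem~\ref{thm:global}. The bound on
$Q$ in \eqref{eq:EQ} is only an average in time. The next result holds
at every instant.

\begin{proposition}\label{prop:L4}
There exists $a_0>0$ such that, if $\theta\in S(\eps)$,
$0<\sqrt\eps\le a\le a_0$ and $\eta^2=\eps+a^4$, then for all $t$ and $y$
\[
\|s\|_{L^2(\Omega_y)}\le Ca^2,\qquad
\|Df\|_\chi^2+\|f^2\|_\chi^2\le C\eta^2.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the damped modes.}
Let $w$ lie in the range of $P$ and satisfy $\pa_tw+Lw=g$. By
\eqref{eq:coer} and Lemma~\ref{lem:weight} there is a constant
$\eta_1>0$ such that, for weights with parameter at most $\eta_1$,
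\begin{equation}\label{eq:damp}
\frac d{dt}\|w\|_\chi^2+c\|w\|_{1,\chi}^2\le C\|g\|_\chi^2.
\end{equation}
We apply this first to
\[
\pa_ts+Ls=P\bigl(\eps K\theta+N(\theta,\theta)\bigr),
\]
with the parameter $\eta_1$. The right side has norm $O(a^2)$ by
\eqref{eq:grad}. Integrating from $t=-\infty$ gives the first
assertion. By \eqref{eq:U} it follows that
\begin{equation}\label{eq:Us}
\|Us\|_\infty\le Ca^2.
\end{equation}

From now on $\eta^2=\eps+a^4$, so that $\eta\le\eta_1$ if $a_0$ is
small. The letter $J$ denotes any interval of length $\eta^{-2}$. The
equation for $f$ is
\begin{equation}\label{eq:f}
\pa_tf+\nu^2f=\eps FK\theta+FN(\theta,\theta).
\end{equation}
Since $F$ annihilates odd functions, \eqref{eq:N} and \eqref{eq:EQ} give
$\|\pa_tf\|_\chi\le C(Q^{1/2}+\eps)$. On odd functions $L\ge2$, and we
can define
\[
s_0=-L^{-1}Z(f^2),\qquad w=s-s_0.
\]
Then
\[
\pa_tw+Lw=\eps PK\theta+P\Rc-\pa_ts_0,
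\]
and the right side has norm at most $C(aQ^{1/2}+\eps)$. Use
\eqref{eq:damp} from $t=-\infty$, together with \eqref{eq:EQ} and
$\eps^2\eta^{-2}\le\eps\le a^2$. This yields first
$\sup_t\|w\|_\chi^2\le Ca^2$, and then
\begin{equation}\label{eq:w}
\int_J\|w\|_{1,\chi}^2\le Ca^2.
\end{equation}

Put
\[
v=\nu f,\qquad\Gamma=L^{-1/2}Z,\qquad h=\Gamma(f^2),\qquad
H=\|v\|_\chi^2+\|f^2\|_\chi^2.
\]
The norms $\|v\|_\chi$ and $\|Df\|_\chi$ are comparable. The integral in
\eqref{eq:sign} equals $-\int\zeta Ls_0\,dz$, which has the form
$ms_0$. Therefore
\begin{equation}\label{eq:chain}
\|f^2\|_\chi\le C\|s_0\|_\chi+Ca\|v\|_\chi,\qquad
\|s_0\|_\chi\le C\|h\|_\chi\le C\|f^2\|_\chi.
\end{equation}
As $s_0=s-w$, we deduce from \eqref{eq:coer}, \eqref{eq:EQ} and
\eqref{eq:w} that
\begin{equation}\label{eq:H}
\int_JH\le C.
\end{equation}

\emph{Step 2: the reduced equation.}
We claim that
\begin{equation}\label{eq:red}
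\pa_tf+\nu v+f\,\Gamma^*h=\nu\,\Cc+\rho,
\end{equation}
where $\Cc$ is a finite sum of terms $m_1[(m_2f)\,m_3(f^2)]$, and
\begin{equation}\label{eq:rho}
\|\rho\|_\chi\le C\bigl(\eps+a\|w\|_{1,\chi}+a^2Q^{1/2}\bigr).
\end{equation}
Indeed, with $n=N(\theta_c,s_0)+N(s_0,\theta_c)$,
\[
N(\theta,\theta)=N(\theta_c,\theta_c)+n+N(\theta_c,w)+N(w,\theta_c)+N(s,s).
\]
The first term is odd and drops out of \eqref{eq:f}. The last three
terms and $\eps K\theta$ can be put in $\rho$; for $N(s,s)$ we use
\eqref{eq:Us}. Since $\beta\Theta_\kappa-\Theta$ vanishes at $\kappa_c$,
\[
Fn=\int_0^\pi\Theta\,n\,dz+\nu\,mn,
\]
and $mn$ can be put in $\Cc$.

It remains to compute the integral. We write $\simeq$ for equality up
to terms of the form $(m_1Df)\,m_2(f^2)$, possibly integrated in $z$.
These have norm $O(a^2Q^{1/2})$ and belong to $\rho$. We use
\eqref{eq:div}, the identity
\[
2\nabla_xf\cdot\nabla_xg+f\Delta_xg=D(fg)-gDf,
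\]
and integration by parts in $z$, where $\Theta=0$ at both ends. First,
\begin{align*}
\int\Theta\,U\theta_c\cdot\nabla s_0\,dz
&\simeq\int\bigl(\kappa_c^{-1}W'\Theta\,\nabla_xf\cdot\nabla_xs_0
+W\Theta\,f\,\pa_zs_0\bigr)dz\\
&\simeq-f\,Z^*s_0+D\int\frac{W'\Theta}{2\kappa_c}\,fs_0\,dz.
\end{align*}
Secondly, writing $Us_0=(\nabla_x\pa_z\phi,-\Delta_x\phi)$,
\begin{align*}
\int\Theta\,Us_0\cdot\nabla\theta_c\,dz
&\simeq\int\bigl(\Theta^2\,\nabla_x\pa_z\phi\cdot\nabla_xf
-\Theta\Theta'f\Delta_x\phi\bigr)dz\\
&=\frac12\int\Theta^2\bigl(2\nabla_xf\cdot\nabla_x\pa_z\phi
+f\Delta_x\pa_z\phi\bigr)dz
\simeq\frac12\,D\int\Theta^2f\,\pa_z\phi\,dz.
\end{align*}
Now $Z^*s_0=-\Gamma^*h$, and $D=\nu m$ on the functions that occur
here. This proves \eqref{eq:red}. The form of $\Cc$ shows that
\begin{equation}\label{eq:C}
\|\Cc\|_\chi\le Ca\|f^2\|_\chi,\qquad
\|\pa_t\Cc\|_\chi\le Ca^2\|\pa_tf\|_\chi.
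\end{equation}
Also, by \eqref{eq:rho}, \eqref{eq:w} and \eqref{eq:EQ},
\begin{equation}\label{eq:rho2}
\int_J\|\rho\|_\chi^2\le C(\eps^2\eta^{-2}+a^4)\le C\eta^2.
\end{equation}

\emph{Step 3: the approximate Lyapunov functional.}
Define
\[
\Phi=\tfrac12\|v\|_\chi^2+\tfrac14\|h\|_\chi^2-\langle\Cc,v\rangle_\chi.
\]
By \eqref{eq:chain} and \eqref{eq:C}, $cH\le\Phi\le CH$ if $a_0$ is
small. Pair \eqref{eq:red} with $\pa_tf$. Lemma~\ref{lem:weight} shows
that the identities
\begin{align*}
\langle\nu v,\pa_tf\rangle_\chi&=\langle v,\pa_tv\rangle_\chi,\\
\langle f\,\Gamma^*h,\pa_tf\rangle_\chi&=\tfrac12\langle h,\pa_th\rangle_\chi,\\
\langle\nu\,\Cc,\pa_tf\rangle_\chi&=\frac d{dt}\langle\Cc,v\rangle_\chi
-\langle\pa_t\Cc,v\rangle_\chi
\end{align*}
hold up to errors $O(\eta H^{1/2}\|\pa_tf\|_\chi)$. Since $a^2\le\eta$,
the term $\langle\pa_t\Cc,v\rangle_\chi$ is of this size too. Thus
\[
\Phi'+\|\pa_tf\|_\chi^2\le C\bigl(\eta H^{1/2}+\|\rho\|_\chi\bigr)
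\|\pa_tf\|_\chi,
\]
and consequently $\Phi'\le C(\eta^2H+\|\rho\|_\chi^2)$.

Given $t$, take $J=[t-\eta^{-2},t]$. By \eqref{eq:H} there is $t_0\in J$
with $\Phi(t_0)\le C\eta^2$. By \eqref{eq:H} and \eqref{eq:rho2},
$\Phi(t)\le\Phi(t_0)+C\eta^2$. Hence $H(t)\le C\eta^2$.
\end{proof}

The last ingredient is a quantitative form of the classical fact that
the Helmholtz equation has no nonzero solution in $L^4(\R^2)$.

\begin{proposition}\label{prop:rellich}
If $0<\eta\le1/2$ and $f$ is smooth on $B=B(y,1/\eta)$, then
\[
|f(y)|^4\log(1/\eta)\le C\int_Bf^4+C\eta^{-2}\Bigl(\int_B|Df|^2\Bigr)^2.
\]
\end{proposition}

\begin{proof}
Let $\bar f(r)$ and $g(r)$ be the means of $f$ and $Df$ over the circle
$|x-y|=r$. Variation of constants in Bessel's equation gives
\[
\bar f(r)=f(y)J_0(k_cr)+\frac\pi2\int_0^r
\bigl(J_0(k_cr')Y_0(k_cr)-Y_0(k_cr')J_0(k_cr)\bigr)g(r')\,r'dr'.
\]
For $r\ge1$ we have $|J_0(k_cr)|+|Y_0(k_cr)|\le Cr^{-1/2}$ and
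$\int_0^r(J_0^2+Y_0^2)(k_cr')\,r'dr'\le Cr$. By Cauchy--Schwarz the last
term is then at most $C\|Df\|_{L^2(B)}$. Take fourth powers and
integrate over $1\le|x-y|\le1/\eta$. The result follows from Jensen's
inequality and from
$\int_1^{1/\eta}J_0(k_cr)^4\,r\,dr\ge c\log(1/\eta)$.
\end{proof}

\section{Optimality of the exponent}
\begin{theorem}\label{thm:lower}
For small $\eps>0$ there exists $\theta\in S(\eps)$ with
\[
\|\theta\|_\infty\ge c\,\eps^{1/4}|\log\eps|^{-1/2}.
\]
\end{theorem}

We follow a focusing solution of the linear problem from $t=-\infty$.
As in \cite{Gr}, the error is small because its source grows faster
than any linear mode. In this section $\ell=\eps^{-1/2}$, and norms
without an index are those of $L^2(\Omega)$.

\begin{proof}
Let $-\lambda(\kappa,\eps)$ be the lowest eigenvalue of
$L_\kappa-\eps K_\kappa$, with even normalized eigenfunction
$\Theta_{\kappa,\eps}$ depending continuously on $(\kappa,\eps)$. By
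Lemma~\ref{lem:spec}, uniformly in $\kappa$,
\[
\lambda(\kappa,\eps)=-\mu(\kappa)
+\eps\langle K_\kappa\Theta_\kappa,\Theta_\kappa\rangle+O(\eps^2).
\]
Put $\lambda_0=\langle W,\Theta\rangle>0$. The expansion gives
$\sup_\kappa\lambda(\kappa,2\eps)=2\eps(\lambda_0+o(1))$, whence
\begin{equation}\label{eq:growth}
L-\eps K=\tfrac12L+\tfrac12(L-2\eps K)\ge\tfrac12A^2-\tfrac98\lambda_0\eps.
\end{equation}
It also allows us to fix $\delta>0$ such that
$\frac34\lambda_0\eps\le\lambda(k^2,\eps)\le2\lambda_0\eps$ for
$k\in I=[k_c,k_c+\delta/\ell]$.

Let $\alpha^2=\gamma/(\ell\log\ell)$, where $\gamma>0$ is a small
constant to be chosen. The even function
\[
\psi(t,x,z)=\frac\alpha{|I|}\int_Ie^{\lambda(k^2,\eps)t}\,
\Theta_{k^2,\eps}(z)\,J_0(k|x|)\,dk
\]
solves $\pa_t\psi+L\psi=\eps K\psi$. Put
$\alpha_t=\alpha e^{3\lambda_0\eps t/4}$ and $\omega=(1+|x|)^{-1/2}$. For
$t\le0$, the decay of the Bessel functions and Plancherel's formula give
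\[
|\psi|+|\nabla\psi|+|U\psi|\le C\alpha_t\omega,\qquad
\|\psi\|^2+\|\nabla\psi\|^2\le C\ell\alpha_t^2.
\]
Integrating separately over $|x|<\ell$ and $|x|>\ell$, we deduce that
\begin{equation}\label{eq:source}
\|N(\psi,\psi)\|^2\le C\alpha_t^4\log\ell.
\end{equation}

For $j>1/\eps$ let $\theta_j$ be the solution of \eqref{eq:B} with
$\theta_j(-j)=\psi(-j)$. It has finite energy, and $w=\theta_j-\psi$
satisfies
\[
\pa_tw+(L-\eps K)w=N(\theta_j,w)+N(w,\psi)+N(\psi,\psi).
\]
Pair this with $w$. The first term on the right gives zero. Let $w_e$
and $w_o$ be the even and odd parts of $w$, so that $\|w_o\|\le\|Aw\|$.
By parity the other two terms give
\[
\langle N(w_e,\psi),w_o\rangle+\langle N(w_o,\psi),w_e\rangle
+\langle N(\psi,\psi),w_o\rangle.
\]
The first two of these are bounded by
$C\alpha\|Aw\|(\|\omega Uw_e\|+\|\omega w_e\|)$. By
Lemma~\ref{lem:trace} below, this is at most
\[
C\gamma^{1/2}\bigl(\|Aw\|^2+\eps\|w\|^2\bigr).
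\]
For small $\gamma$, \eqref{eq:growth} and \eqref{eq:source} now yield
\[
\frac d{dt}\|w\|^2+\tfrac12\|Aw\|^2\le\tfrac52\lambda_0\eps\|w\|^2
+C\alpha^4e^{3\lambda_0\eps t}\log\ell,\qquad-j\le t\le0.
\]
Since $3>5/2$ and $\eps^{-1}\alpha^2\log\ell=\gamma\ell$, Gronwall's
inequality gives, uniformly in $j$,
\[
\sup_{-j\le t\le0}\|w\|^2+\int_{-1/\eps}^0\|Aw\|^2\,dt\le C\gamma\ell\alpha^2.
\]

Consequently there is $t_j\in[-1/\eps,0]$ at which
$\ell^{-1}\|w\|^2+\ell\|Aw\|^2\le C\gamma\alpha^2$. By
Lemma~\ref{lem:trace},
$\|w(t_j)\|_{L^2(\Omega_0)}\le C\gamma^{1/2}\alpha$. On the other hand,
$\|\psi(t_j)\|_{L^2(\Omega_0)}\ge c\alpha$, because
$\Theta_{k^2,\eps}$ is close to $\Theta$ and $J_0(k|x|)\ge c$ for
$k\in I$, $|x|\le1$. These constants do not depend on $\gamma$. Fixing
$\gamma$ small, we obtain
\[
\|\theta_j(t_j)\|_{L^2(\Omega_0)}\ge c\alpha/2.
\]
By \eqref{eq:max} the $\theta_j$ are uniformly bounded. A subsequence
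converges to an element of $S(\eps)$ whose supremum is at least a
constant times $\alpha$.
\end{proof}

\begin{lemma}\label{lem:trace}
For $g\in L^2(\Omega)$, possibly vector valued, put
\[
X(g)^2=\int_{\R^2}\bigl(\ell^{-1}+\ell\mu(|\xi|^2)\bigr)
\|\hat g(\xi)\|_{L^2(0,\pi)}^2\,d\xi.
\]
Then, for $\ell\ge2$ and $r\ge1$,
\[
\int_{|x|\le r}|g|^2\le CrX(g)^2,\qquad
\|\omega g\|^2\le CX(g)^2\log\ell.
\]
Moreover $X(w)^2+X(Uw)^2\le C(\ell^{-1}\|w\|^2+\ell\|Aw\|^2)$.
\end{lemma}

\begin{proof}
The part of $g$ with frequencies $\bigl||\xi|-k_c\bigr|>k_c/2$ has norm at
most $CX(g)$, since $\mu\ge c$ there. For $|k-k_c|\le k_c/2$ we use the
trace inequality \cite{AH}
\[
\int_{|x|\le r}\Bigl|\int_{S^1}e^{ikx\cdot e}\varphi(e)\,de\Bigr|^2dx
\le Cr\|\varphi\|_{L^2(S^1)}^2.
\]
Write the other part of $g$ in polar frequency coordinates, and apply
Minkowski's inequality and Cauchy--Schwarz in $k$. The first estimate
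follows, because $\int(\ell^{-1}+c\ell(k-k_c)^2)^{-1}dk\le C$.

For the second estimate, sum the first over dyadic radii up to $\ell$
and use $\omega^2\le\ell^{-1}$ for $|x|\ge\ell$. The last estimate holds
because $L_\kappa\ge\mu(\kappa)$ and the symbol of $U$ is bounded.
\end{proof}

\section{Estimates for the linear problem}
The symbols of $K$ and $L$ are $K_\kappa=R_c\kappa G_\kappa$ and
$L_\kappa=\kappa-\pa_z^2-K_\kappa$, where $G_\kappa$ is the inverse of
the operator associated with $\fa_\kappa$. For rigid plates, part (ii)
of the next lemma is familiar from numerical work \cite{Ch}. We give a
proof which can be checked by hand.

\begin{lemma}\label{lem:spec}~\\
(i) The lowest eigenvalue $\mu(\kappa)\le\kappa+1$ of $L_\kappa$ is
simple and has an even eigenfunction. The rest of the spectrum lies in
$[\kappa+2,\infty)$.\\
(ii) We have $\mu\ge0$, with equality at exactly one point $\kappa_c$.
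Furthermore $\mu''(\kappa_c)>0$ and $0<\kappa_c\le1.3$.
\end{lemma}

\begin{proof}
The pair $w=\sin^2z$, $g=\sin z$ in \eqref{eq:Rc} gives
\begin{equation}\label{eq:trial}
R(\kappa)\le\frac{9\pi^2}{32}
\Bigl(\frac2\kappa+3+\frac{11}8\kappa+\frac38\kappa^2\Bigr).
\end{equation}
Taking $\kappa=1$ we see that $R_c<18.8$.

Since $\mathcal V\subset H^2\cap H_0^1$, the operator $L_\kappa$ is
bounded below by the one which is diagonal in the basis $\sin nz$, with
entries $\kappa+n^2-R_c\kappa(\kappa+n^2)^{-2}$. For $n\ge2$ these
entries exceed $\kappa+2$. The odd functions are spanned by the
$\sin nz$ with $n$ even, and the trial function $\sin z$ gives
$\mu\le\kappa+1$. So (i) follows from the min-max principle.

By \eqref{eq:Rc}, $L_\kappa\ge(1-R_c/R(\kappa))\fb_\kappa$, and $L_\kappa$
has a kernel when $R(\kappa)=R_c$. It therefore suffices to prove that
$R$ has a unique minimum, which is nondegenerate and lies in
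$(0,1.3]$. For free plates $R(\kappa)=(1+\kappa)^3/\kappa$, and this is
clear. For rigid plates $R$ is larger, so its minimum is attained. We
treat this case from now on.

Let a dot denote $\kappa\,d/d\kappa$, and let $(w,g)$ be an optimal pair
with $\fa[w]=\fb[g]=1$. Put
\[
\sigma=\langle w,g\rangle=(\kappa R)^{-1/2},\quad
p=\dot\fa[w]=2\kappa\|w'\|^2+2\kappa^2\|w\|^2,\quad
q=\dot\fb[g]=\kappa\|g\|^2.
\]
On $H^2_0(0,\pi)$ the inequalities of Wirtinger and Poincar\'e give
$\|w''\|^2\ge4\|w'\|^2\ge4\|w\|^2$. Hence, as quadratic forms,
\[
0\le\dot\fa\le\bar p\,\fa,\qquad0\le\dot\fb\le\bar q\,\fb,\qquad
\bar p=\frac{2\kappa+2\kappa^2}{4+2\kappa+\kappa^2},\quad
\bar q=\frac\kappa{1+\kappa}.
\]
Both $\bar p$ and $\bar q$ increase with $\kappa$.

At a minimum of $R$, differentiation of the quotient in \eqref{eq:Rc}
gives $p+q=1$. Since $\bar p+\bar q<1$ at $\kappa=0.8$, this forces
$\kappa>0.8$. We also have
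\[
\sigma^2\le\|w\|^2\|g\|^2,\qquad
\|w\|^2\le(4+2\kappa+\kappa^2)^{-1},\qquad\|g\|^2\le(1+\kappa)^{-1}.
\]
These imply $q\ge(4+2\kappa+\kappa^2)/R$ and $p\ge2(1+\kappa)^2/R$. Thus
$3+3(1+\kappa)^2\le R_c<18.8$, and $\kappa<1.3$. It remains to show that
every critical point of $R$ in $[0.8,1.3]$ is a nondegenerate local
minimum.

On this interval $\bar p\le0.73$ and $\bar q\le0.57$. Also $R\le19.4$,
because the right side of \eqref{eq:trial} is convex. The number
$\sigma$ is the largest singular value of the pairing
$\langle w,g\rangle$ for the norms $\fa^{1/2}$ and $\fb^{1/2}$. By
comparison with free plates, the odd singular values are at most
$(\kappa+4)^{-3/2}<\sigma$, and the other even ones are at most
$(\kappa+9)^{-3/2}\le\sigma/5$. So $\sigma$ is simple and analytic, and
we may restrict to even functions.

Let $Y$ be the operator of the form $2\langle w,g\rangle$ with respect
to the scalar product $\mathfrak m=\fa\oplus\fb$. The vectors
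$e_\pm=(w,\pm g)/\sqrt2$ are eigenvectors of $Y$ with eigenvalues
$\pm\sigma$. Let $e^\perp$ be the component of $\dot{\mathfrak m}e_+$
orthogonal to $e_+$. Differentiating the eigenvalue equation twice gives
\[
(\log\sigma)^{\cdot\cdot}=-\ddot{\mathfrak m}[e_+]
+\dot{\mathfrak m}[e_+]^2
+2\sigma\bigl\langle(\sigma-Y)^{-1}e^\perp,e^\perp\bigr\rangle.
\]
Here $\ddot{\mathfrak m}[e_+]\ge\dot{\mathfrak m}[e_+]=(p+q)/2$. The
component of $e^\perp$ along $e_-$ is $(p-q)/2$. The rest of $e^\perp$
has squared norm at most $\frac12(p(\bar p-p)+q(\bar q-q))$, and on it
$\sigma(\sigma-Y)^{-1}\le5/4$. At a critical point we again have
$p+q=1$. Since $\log R=-\log\kappa-2\log\sigma$, we conclude that
\[
(\log R)^{\cdot\cdot}\ge2pq-\tfrac52\bigl(p(0.73-p)+q(0.57-q)\bigr)
=3q^2-2.6\,q+0.675>0.1.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:weight}
Let $\Lambda$ be a Fourier multiplier in $x$ whose symbol acts between
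Hilbert spaces and has bounded derivatives of orders $1$ and $2$. Then,
with constants depending only on these bounds,
\[
|\langle\Lambda g,h\rangle_\chi-\langle g,\Lambda^*h\rangle_\chi|
\le C\eta\|g\|_\chi\|h\|_\chi.
\]
If the symbol is also bounded, then $\Lambda$ is bounded for
$\|\cdot\|_\chi$, uniformly in $\eta$ and $y$.

The first statement applies to $A$. Both apply to the multipliers $m$,
to $K$ and $P$, and to the derivatives of $U$ of order at most $2$. They
also apply to $PA^{-1}$ and $\nabla PA^{-1}$, for any choice of $\beta$.
\end{lemma}

\begin{proof}
We may take $y=0$. Commuting $\Lambda$ with the polynomial $\chi^{-1}$
gives
\[
\chi\Lambda\chi^{-1}=\Lambda-2i\eta^2\chi\,x\cdot(\nabla_\xi\Lambda)
-\eta^2\chi\,(\Delta_\xi\Lambda).
\]
Since $\eta|x|\chi\le1$, the operator $\chi\Lambda\chi^{-1}-\Lambda$ has
norm $O(\eta)$ on $L^2$. The same holds for $\Lambda^*$, and both
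statements follow.

The symbol bounds for $K$ and $U$ follow from the elliptic estimates
\[
\|\pa_z^jG_\kappa\|\le C(1+\kappa)^{j/2-2},\qquad0\le j\le4,
\]
and from $\pa_\kappa G_\kappa=-2G_\kappa(\kappa-\pa_z^2)G_\kappa$.

For a square root $A\ge d>0$ of $L$, the identities
\[
A\,\pa A+\pa A\,A=\pa L,\qquad
A\,\pa\pa'A+\pa\pa'A\,A=\pa\pa'L-\pa A\,\pa'A-\pa'A\,\pa A
\]
bound the derivatives of $A$ by the right sides divided by $2d$. For
large $|\xi|$ we may take $d=c|\xi|$, while $\|\pa_\xi L\|\le C|\xi|$ and
$\|\pa_\xi^2L\|\le C$. For bounded $|\xi|$, let $\Pi$ be the projection
on $\Theta_\kappa$ and write
\[
A=(L+\Pi)^{1/2}+(\nu-\sqrt{\mu+1})\,\Pi.
\]
The same argument applies to $L+\Pi\ge1$, and the last term is smooth.

Finally, $PA^{-1}$ is smooth because $1-\beta$ vanishes near $\kappa_c$.
Its symbol and that of $\nabla PA^{-1}$ are bounded, since
$L\ge-\Delta-C$. Their derivatives are bounded by the resolvent formula.
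(To obtain \eqref{eq:coer}, use $\widetilde PA^{-1}$, where
$\widetilde P$ is built from a cut-off function supported in
$\{\beta=1\}$, so that $\widetilde PP=P$.)
\end{proof}

\end{document}
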